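\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\fB}{\mathcal{B}}
\newcommand{\fC}{\mathcal{C}}
\newcommand{\fE}{\mathcal{E}}
\newcommand{\fG}{\mathcal{G}}
\newcommand{\fI}{\mathcal{I}}
\newcommand{\fP}{\mathcal{P}}
\newcommand{\fR}{\mathcal{R}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\MA}{\operatorname{MA}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
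\numberwithin{equation}{section}

\begin{document}
\title{Global restriction estimates for convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the affine Fourier restriction conjecture, on the scaling line and in the full range of exponents, for all tame convex hypersurfaces of every dimension $d\geq2$. These include the algebraic ones, for which the constant depends only on the dimension, exponent and degree, as well as compact analytic and exponentially flat ones. The main ingredient is a weighted orthogonality theorem, which also gives the reverse square function estimate at the sharp exponent for an arbitrary convex body.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
This article concerns Fourier restriction to convex hypersurfaces of dimension $d\geq2$ that may be unbounded and whose curvature may degenerate. We write such a hypersurface as
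\begin{align*}
\Sigma:=\{\Xi(\xi):\xi\in U\},\qquad \Xi(\xi):=(\xi,\phi(\xi)),
\end{align*}
where $U\subseteq\R^d$ is open and convex, and $\phi\colon U\to\R$ is convex and $C^2$ outside a closed null set.

Our starting point is Bruce's study \cite{Bruce} of the hyperboloid $\phi(\xi)=\sqrt{1+|\xi|^2}$. Its curvature tends to zero at infinity, yet with its Lorentz-invariant measure it obeys the estimates of the paraboloid in the bilinear range. That measure is the affine surface measure, which is expected to have the same effect on every convex hypersurface, with or without symmetries. Sj\"olin \cite{Sjolin} proved this for plane curves, and Carbery and Ziesler \cite{CZ} took up the question in higher dimensions. Oberlin \cite{Oberlin} obtained uniform extension estimates into $L^q$ for $q>4$ (restricted type at $q=4$) under a bounded multiplicity hypothesis. Further results cover various surfaces of revolution \cite{CKZ}, \cite{Stovall} and, with a small loss, the Stein--Tomas exponent for smooth surfaces in $\R^3$ \cite{Li}.

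The nondegenerate theory changed in 2026. The local smoothing theorem of OpenAI \cite{OpenAI} gives the restriction conjecture for the sphere and paraboloid off the scaling line. Building on it, Chung \cite{Chung} reached the scaling line for the sphere, and Temur \cite{Temur} proved reverse square function estimates for the cone and for compact pieces of elliptic quadrics. These results rest on a conserved current attached to the wave equation, and they concern fixed quadrics. Temur notes that even smooth elliptic perturbations would require a further argument.

We now state our results. Put $w:=(\det D^2\phi)^{1/(d+2)}$. The affine surface measure and its extension operator are
\begin{align*}
d\mu:=w\,d\xi,\qquad \fE f(x,t):=\int_U e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\mu(\xi).
\end{align*}

\begin{conjecture}\label{conj}
If $q=\frac{d+2}{d}p'>\frac{2(d+1)}{d}$, then
\begin{align}\label{main}
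\|\fE f\|_{L^q(\R^{d+1})}\leq C\|f\|_{L^p(\mu)}
\end{align}
with $C$ independent of $\phi$.
\end{conjecture}

We call a family of functions \emph{tame} if it is a definable family in some o-minimal expansion of the real field \cite{vdD}. Examples are the semialgebraic functions of bounded complexity, any function analytic near a closed ball, and finite-parameter families built from these using $\exp$ and $\log$. Tame functions are automatically $C^2$ outside a closed null set. For a bounded open convex set $\Omega\subset\R^n$, the \emph{Macbeath region} of $p\in\Omega$ is
\begin{align*}
M(p)=M_\Omega(p):=\{k:p\pm k\in\overline\Omega\}.
\end{align*}
If $\Omega$ is a ball and $p$ has depth $1/R$, this is essentially the usual $R^{-1/2}\times\dots\times R^{-1/2}\times R^{-1}$ box. Our main results are the following.

\begin{theorem}\label{restriction}
For every tame family of convex functions and every $q=\frac{d+2}{d}p'>\frac{2(d+1)}{d}$, estimate \eqref{main} holds with one constant for the whole family.
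\end{theorem}

\begin{theorem}\label{square}
Let $n\geq2$, $R\geq2$, and let $\Omega\subset\R^n$ be any bounded open convex set. Let $\fP\subset\Omega$ be finite, and suppose that $\Omega-\Omega\subseteq RM(p)$ for $p\in\fP$ and that the sets $p+\frac12M(p)$ have overlap at most $m$. If $u_p$ are Schwartz functions with Fourier support in $p+\frac12M(p)$, then for every $\eps>0$,
\begin{align*}
\Big\|\sum_pu_p\Big\|_{\frac{2n}{n-1}}\leq C_{n,m,\eps}R^\eps\Big\|\Big(\sum_p|u_p|^2\Big)^{1/2}\Big\|_{\frac{2n}{n-1}}.
\end{align*}
\end{theorem}

Thus Conjecture \ref{conj} holds for the boundaries of all convex semialgebraic sets, uniformly in the degree. For $d\geq3$ we know of no published proof of this even at the Stein--Tomas exponent. The hyperboloid is one instance. Adding the slicing result \cite[Proposition 6.1]{Bruce} and interpolating gives all the estimates with $p<q$ conjectured in \cite{Bruce}. Theorem \ref{square} requires neither tameness nor smoothness; in the plane, estimates of this kind go back to Seeger and Ziesler \cite{SZ}. We do not prove Conjecture \ref{conj} without tameness. In that generality we obtain the critical estimate with an $R^\eps$ loss (Proposition \ref{local}).

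The idea of using the quaternionic Monge--Amp\`ere equation comes from \cite{OpenAI}, which we know through the account in \cite{Temur}. We assume no result from those papers, and we use the equation only to construct weights. In place of a conserved current we use an entropy argument, similar in spirit to the projection theorems in \cite{HS}, \cite{Orponen}, \cite{Wu}, together with the broad--narrow method of Bourgain and Guth \cite{BG}.

Section \ref{optimality} shows that our exponents are optimal, and Section \ref{weights} constructs the weights. Section \ref{narrow section} states the weighted orthogonality theorem and treats its narrow case. Section \ref{rigidity} contains the entropy argument, and Section \ref{induction} combines the two to prove Theorem \ref{square}. Section \ref{removal} proves Theorem \ref{restriction}, and Section \ref{improvements} describes what remains open.

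\medskip
{\bf Notation.} A \emph{body} is a compact, origin-symmetric convex set $B$ with nonempty interior. Its polar is $B^\circ$ and its gauge is $\|\cdot\|_B$. For bodies, $B\lesssim B'$ means $B\subseteq CB'$, and $B\sim B'$ means that this holds both ways. Every body has an \emph{Auerbach basis} $y_1,\dots,y_n\in\partial B$, with $B\subseteq\sum[-y_i,y_i]$. We write $B_R$ for the centered ball, $\avg$ for an average, and \emph{spectrum} for Fourier support. Functions denoted by $u$ are Schwartz. We put $N:=d+1$ and $q_n:=\frac{2n}{n-1}$.

\section{Optimality of the exponents}\label{optimality}
We briefly recall the standard examples.

\begin{proposition}
If $\mu\neq0$ and \eqref{main} holds, then $q>q_N$ and $q\geq\frac{d+2}{d}p'$. If \eqref{main} holds uniformly for the functions $a\phi$, $a>0$, then $q=\frac{d+2}{d}p'$.
\end{proposition}
\begin{proof}
Work near a point where $\phi$ is $C^2$ and $w>0$. Let $fw$ be a bump function. Then $\|\fE f(\cdot,t)\|_2$ is constant and $\||x|\fE f(\cdot,t)\|_2\lesssim t$ for $t\geq1$. H\"older's inequality gives $\|\fE f(\cdot,t)\|_q^q\gtrsim t^{-d(q/2-1)}$ for $q\geq2$, which forces $q>q_N$. Testing on balls of radius $\delta\to0$ gives $\delta^{d-(d+2)/q}\lesssim\delta^{d/p}$. Finally, replacing $\phi$ by $a\phi$ multiplies the operator norm by $a^{\frac{d}{(d+2)p'}-\frac1q}$.
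\end{proof}

The exponent in Theorem \ref{square} is already optimal for the ball. If the $\widehat{u_p}$ are nonnegative bumps at depth $1/R$ with $u_p(0)=1$, and $q>q_n$, then the two $L^q$ norms are $\gtrsim R^{(n-1)/2}$ and $\lesssim R^{(n-1)/4+n/(2q)}$, respectively.

\section{Weights from the Monge--Amp\`ere equation}\label{weights}
A \emph{weight system} on $\R^n$ is a positive function $\Psi(z,B)$ of a point and a body, measurable in $z$, such that for some constant $a$,
\begin{align}
&\Psi(z,B')\leq a\Psi(z,B)\quad\text{if }B\subseteq2B',\tag{W1}\\
&\Psi(z+y,B)\leq a(1+\|y\|_B)\Psi(z,B),\tag{W2}\\
&\textstyle\int_{-1}^1\Psi(z+ry,B)\,dr\leq a\log(2+\|y\|_B)\,\Psi(z,B+[-y,y]).\tag{W3}
\end{align}
Implicit constants may depend on $a$. We write
\begin{align*}
\Psi[u,B]:=\int|u(z)|^2\Psi(z,B)\,dz.
\end{align*}
The axioms are affinely invariant. They also pass to subspaces: given a point $z_0$ and a body $B_0$, the function $\Psi(z_0+z,B+B_0)$ is a weight system on any subspace, with the same constant.

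Let $K\geq2$ and $B\subseteq B'\subseteq KB$. By (W1), $\Psi(z,B)\leq K^C\Psi(z,B')$. Applying (W3) along an Auerbach basis of $B'$ gives
\begin{align}\label{average}
\avg_{z+B'}\Psi(\cdot,B)\lesssim(\log K)^n\Psi(z,B').
\end{align}
If the spectrum of $u$ lies in a translate of $C(B')^\circ$, then $|u|^2$ is dominated by its convolution with a rapidly decaying kernel adapted to $B'$. Hence, by \eqref{average} and (W2),
\begin{align}\label{constancy}
\Psi[u,B]\lesssim(\log K)^n\Psi[u,B'].
\end{align}

\begin{lemma}\label{superharmonic}
Let $F\colon(\R^n)^3\to(0,\infty)$ be bounded and continuous. Suppose that $\lambda\mapsto F(b+\lambda\otimes y)$ is superharmonic on $\R^3$ for all $b\in(\R^n)^3$ and $y\in\R^n$, where $\lambda\otimes y:=(\lambda_1y,\lambda_2y,\lambda_3y)$. Then $\Psi(z,B):=\avg_{(z+B)\times B\times B}F$ is a weight system with $a=a(n)$.
\end{lemma}
\begin{proof}
Applying the mean value inequality along each vector of an Auerbach basis of $B$, on balls of radius $6$, we get
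\begin{align}\label{infimum}
\Psi(z,B)\lesssim\inf_{(z+2B)\times2B\times2B}F.
\end{align}
This gives (W1), and also (W2) and (W3) when $K:=\|y\|_B\leq1$. For $K\geq1$, let $h(\lambda)$ be the average of $F(\cdot+\lambda\otimes y/K)$ over $(z+B)\times B\times B$. Then $h$ is positive and superharmonic, and $h(re_1)=\Psi(z+ry/K,B)$. By \eqref{infimum}, $h\gtrsim h(re_1)$ on the unit ball about $re_1$. Comparison with the Newtonian kernel gives $h(0)\gtrsim h(Ke_1)/K$, which is (W2).

Next, write $h(\lambda)=c+\int|\lambda-\lambda'|^{-1}d\sigma(\lambda')$ with $c,\sigma\geq0$. Averaging over unit balls shows that $h(re_1)\lesssim c+\int(1+|re_1-\lambda'|)^{-1}d\sigma$. Therefore
\begin{align*}
\avg_{|r|\leq K}h(re_1)\lesssim\log(2+K)\Big(c+\int\frac{d\sigma}{K+|\lambda'|}\Big)\lesssim\log(2+K)\avg_{[-K,K]^3}h.
\end{align*}
The convolution of the uniform probability measures on $B$ and $[-y,y]$ has density at most $(K|B|)^{-1}\lesssim|B+[-y,y]|^{-1}$. So the last average is $O(\Psi(z,B+[-y,y]))$, proving (W3).
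\end{proof}

A $C^2$ function $\Phi$ on a domain in $\mathbb H^n$ is \emph{plurisubharmonic} if its quaternionic Hessian $(\partial^2\Phi/\partial\bar q_i\partial q_j)$ is nonnegative. Let $\MA\Phi$ be the Moore determinant of this matrix, which is homogeneous of degree $n$ in $\Phi$. We use two known facts about Euclidean balls.
\begin{itemize}
\item If $g>0$ is smooth on the closed ball, then $\MA\Phi=g$ has a plurisubharmonic solution that is smooth on the closed ball and vanishes on the boundary \cite{Alesker2}.
\item If $\Phi,\Phi'$ are smooth and plurisubharmonic and $\Phi\geq\Phi'$ on the boundary, then $\int_{\{\Phi<\Phi'\}}\MA\Phi'\leq\int_{\{\Phi<\Phi'\}}\MA\Phi$. If also $\MA\Phi\leq\MA\Phi'$, then $\Phi\geq\Phi'$ throughout \cite{Alesker1}, \cite{WZ}.
\end{itemize}

\begin{proposition}\label{majorant}
Let $n\geq2$, $R\geq2$, and let $u$ have spectrum in a ball of radius $O(1)$. There is a weight system with $a=a(n)$ such that
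\begin{align*}
\|u\|_{L^{q_n}(B_R)}^2\lesssim\Psi[u,B_1],\qquad\|\Psi(\cdot,B_1)\|_{L^n(B_R)}\lesssim(\log R)^2,\qquad\Psi\lesssim\log R.
\end{align*}
\end{proposition}
\begin{proof}
We may take $R$ large. Since $(q_n/2)'=n$, there is $g\geq0$, supported in $B_{2R}$ and constant on unit cubes $Q$, with $\|g\|_n=1$ and $\|u\|_{L^{q_n}(B_R)}^2\leq\sum_Qg(Q)\sup_Q|u|^2$. By local constancy and (W2), the first estimate will follow from $g\lesssim\Psi(\cdot,B_1)$. Let $G$ be the convolution of $g$ with a Gaussian. Then $0<G\lesssim1$, $\|G\|_n\lesssim1$, and $G(z)\gtrsim g(z')$ for $|z-z'|\leq2$.

Write $q\in\mathbb H^n$ as $p+\mathbf jz+\mathbf k\vartheta$, with $p\in\mathbb C^n$ and $z,\vartheta\in\R^n$. The quaternionic Hessian of $\ell:=\log(1+|p|^2)$ is a multiple of its complex Hessian. So $\ell$ is plurisubharmonic and $\MA\ell=c(1+|p|^2)^{-n-1}$. Put $\rho:=100R^3$ and $\Lambda:=\log(1+\rho^2)$, and solve
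\begin{align*}
\MA\Phi=G(z)^n\MA\ell\quad\text{for }|q|<\rho,\qquad\Phi=0\quad\text{for }|q|=\rho.
\end{align*}
Comparison with $\|G\|_\infty(\ell-\Lambda)$ gives $-C\Lambda\leq\Phi\leq0$. Comparison on unit balls with multiples of $|q-q_0|^2-1$ gives $-\Phi(q)\gtrsim g(z')$ whenever $|p|\leq2$, $|z-z'|\leq1$ and $|q|\leq\rho-1$. For $\lambda>0$, the function $\Phi':=\frac\lambda2(\ell/\Lambda-2)$ takes values in $[-\lambda,-\lambda/2]$. The integral comparison principle therefore yields
\begin{align*}
(\lambda/\Lambda)^n\,|\{\Phi<-\lambda,\ |p|\leq2\}|\lesssim\int\MA\Phi\lesssim\rho^n.
\end{align*}
Using this for $1/R\leq\lambda\leq C\Lambda$, we find that
\begin{align}\label{Ln bound}
\int_{|z|\leq2R,\ |p|\leq2}|\Phi|^n\lesssim\rho^n\Lambda^{n+1}.
\end{align}

It remains to remove $\vartheta$ and to extend to all of space. Let $F_0(z,p):=-\int\Phi\,\beta(\vartheta)\,d\vartheta$, where $\beta$ is a smooth probability density adapted to $|\vartheta|\leq\rho/2$. For a real unit vector $y$, the four second derivatives of $\Phi$ in the directions $y,\mathbf iy,\mathbf jy,\mathbf ky$ have nonnegative sum. Integrating by parts in $\vartheta$, we see that the Laplacian of $\lambda\mapsto F_0(b+\lambda\otimes y)$ is at most $C\Lambda\rho^{-2}$. With $r:=|(z,p)|$ and $C_0$ a large constant, set
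\begin{align*}
F:=\min\Big\{F_0+\frac{C_0\Lambda}{R}\Big(2-\frac{r^2}{100R^4}\Big),\ \frac{5C_0\Lambda R}{r}\Big\}\quad\text{for }r\leq10R^2,
\end{align*}
and $F:=5C_0\Lambda R/r$ elsewhere. Both entries of the minimum are superharmonic in the sense of Lemma \ref{superharmonic}, and the second is the smaller one when $r\geq5R^2$. So that lemma applies to $F$. For $r\leq3R$ the second entry is at least $1\geq g$, which gives $g\lesssim\Psi(\cdot,B_1)$. The other two estimates follow from \eqref{Ln bound}, Jensen's inequality, and $F\lesssim\Lambda$.
\end{proof}

\section{Weighted orthogonality and the narrow estimate}\label{narrow section}
We say that $p,p'\in\Omega$ are \emph{$m$-close} if $p'-p\in m(M(p)\cap M(p'))$, and \emph{close} if this holds with $m=O(1)$. In that case $p'+(p'-p)/m\in\overline\Omega$, so $M(p)\subseteq(1+m)M(p')$ by convexity, and symmetrically. Closeness is transitive up to constants and is preserved by linear surjections. Points of $p+\frac12M(p)$ are $1$-close to $p$. The following theorem is the core of the article.

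\begin{theorem}\label{weighted}
Let $n\geq1$, and let $\Omega,\fP,R,m$ be as in Theorem \ref{square}. If the spectrum of each $u_p$ consists of points $m$-close to $p$, then for every weight system and every $\eps>0$,
\begin{align*}
\Psi\Big[\sum_pu_p,(\Omega-\Omega)^\circ\Big]\lesssim_{m,\eps}R^\eps\sum_p\Psi[u_p,M(p)^\circ].
\end{align*}
\end{theorem}

When $n=1$ we have $\#\fP\lesssim\log R$, and the theorem follows from \eqref{constancy}. Until its proof is completed in Section \ref{induction}, we fix $d\geq1$, assume the theorem for $n=d$, and work toward $n=d+1$.

We first pass to graphs. Let $\phi$ be any convex function on a bounded open convex subset of $\R^d$, and let $\nabla\phi$ denote a choice of subgradient. For $h>0$, let $D(\xi,h)$ be the closure of
\begin{align*}
\{k:\phi(\xi+k)+\phi(\xi-k)-2\phi(\xi)\leq2h\}.
\end{align*}
With $v(\xi):=-\nabla\phi(\xi)$, define
\begin{align*}
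V(\xi,h):=hD(\xi,h)^\circ,\qquad T(\xi,h):=\{(x,t):|t|\leq1/h,\ x-tv(\xi)\in D(\xi,h)^\circ\}.
\end{align*}
For $K\geq1$, convexity gives $D(\xi,h/K)\subseteq D(\xi,h)\subseteq KD(\xi,h/K)$. In particular $V(\xi,h/K)\subseteq V(\xi,h)$. Moreover, if $\zeta\in\xi+\frac34D(\xi,h)$, then
\begin{align}\label{slow}
\tfrac18D(\xi,h)\subseteq D(\zeta,h)\subseteq4D(\xi,h),\qquad v(\zeta)-v(\xi)\in8V(\xi,h),
\end{align}
and so $T(\zeta,h)\sim T(\xi,h)$. To see this, subtract the tangent plane at $\xi$, so that $0\leq\phi\leq2h$ on $\xi+D(\xi,h)$. This gives the first and last claims. For the middle one, write $\zeta=\xi+ck_0$ and apply convexity to $\xi\pm\frac k{1+c}=\frac{(\zeta\pm k)+c(\xi-k_0)}{1+c}$.

The polar of $T(\xi,h)$ is comparable to
\begin{align*}
\Pi(\xi,h):=\{(k,\omega):k\in D(\xi,h),\ |\omega-k\cdot\nabla\phi(\xi)|\leq h\}.
\end{align*}
Suppose that the graph of $\phi$ is the lower boundary of $\Omega$ and that $p=(\xi,\phi(\xi)+h)$. Then $M(p)\subseteq\Pi(\xi,h)$, and $p+\frac13\Pi(\xi,h)$ lies above the graph. Hence
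\begin{align}\label{polar}
M(p)^\circ\sim T(\xi,h)
\end{align}
provided that $p+c\Pi(\xi,h)$ stays below the upper boundary for some $c\sim1$.

Fix $c_0:=10^{-3}$. An \emph{$h$-family} is a finite collection $(u_\xi)$ such that the sets $\xi+c_0D(\xi,h)$ are disjoint and $u_\xi$ has spectrum in
\begin{align*}
\{(\zeta,\tau):\zeta\in\xi+\tfrac12D(\xi,h),\ |\tau-\phi(\zeta)|\leq h\}.
\end{align*}
It is \emph{fine} if in fact $\zeta\in\xi+c_0D(\xi,h)$ and $|\tau-\phi(\zeta)|\leq c_0h$ on the spectrum. It lies \emph{under} $(\xi_0,h_0)$ if all the points $\xi$ and $\zeta$ involved belong to $\xi_0+\frac12D(\xi_0,h_0)$. For $R\geq1$, let $A(R)$ be the least constant such that
\begin{align*}
\Psi\Big[\sum u_\xi,T(\xi_0,h_0)\Big]\leq A(R)\sum\Psi[u_\xi,T(\xi,h_0/R)]
\end{align*}
for all $\phi$, all weight systems with the given constant $a$, and all $(h_0/R)$-families under $(\xi_0,h_0)$. Such a family has $O(R^d)$ members, so $A(R)\lesssim R^C$.

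The particular constants in these definitions do not matter. By (W2), smooth Fourier cutoffs adapted to translates of $cB^\circ$ are bounded on $L^2(\Psi(\cdot,B))$. We may therefore cut each function into $O(1)$ pieces with smaller spectra, recenter, and sort the pieces into $O(1)$ separated collections. We call this \emph{cutting}. It reduces any $h$-family, even one with bounded overlap in place of disjointness, to $O(1)$ fine families, each multiplied by a character $e^{ict}$.

\begin{lemma}\label{graph to body}
If $A(R)\lesssim_\eps R^\eps$ for every $\eps>0$, then Theorem \ref{weighted} holds for $n=d+1$.
\end{lemma}
\begin{proof}
Normalize so that $B_1\subseteq\overline\Omega\subseteq B_n$. By cutting, we may assume that $u_p$ has spectrum in $p+cM(p)$ with $c$ small. Only $O(1)$ points $p$ lie in $B_{1/2}$. Splitting the others into $O(1)$ groups and rotating, we may assume that $p/|p|$ is within $c$ of $-e_n$. Let $\phi$ describe the lower boundary and write $p=(\xi,\phi(\xi)+h_p)$. Then $R^{-1}\lesssim h_p\leq n$, and \eqref{polar} holds.

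Split once more into $O(\log R)$ groups on which $2h_p\leq h\leq4h_p$ for a fixed $h$. Within a group, the sets $\xi+c_0D(\xi,h)$ have bounded overlap, by \eqref{slow} and volume counting. After cutting, we have $O(1)$ many $h$-families under $(0,4n)$. Since $T(0,4n)\sim B_1$, the lemma follows.
\end{proof}

Now consider an $h$-family under $(\xi_0,h_0)$, where $h=h_0/L$ with $L$ large, and put $D_0:=D(\xi_0,h_0)$. Given $e\in\partial D_0$ and $c\in\R$, we say that a center $\xi$ is \emph{near} $(e,c)$ if some $\zeta\in(\xi+\frac12D(\xi,h))\cap(\xi_0+\frac12D_0)$ satisfies
\begin{align}\label{near}
\phi(\zeta+re)\geq\phi(\zeta)+cr-2h\quad\text{whenever }\zeta+re\in\xi_0+\operatorname{int}D_0.
\end{align}
This holds, for instance, if $|e\cdot\nabla\phi(\zeta)-c|\leq h$.

\begin{lemma}\label{narrow}
\textup{(a)} If all centers are near one pair $(e,c)$, then
\begin{align*}
\Psi\Big[\sum u_\xi,T(\xi_0,h_0)\Big]\lesssim_\eps L^\eps\sum\Psi[u_\xi,T(\xi,h)].
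\end{align*}
\textup{(b)} There are $O(\log L)$ pairs such that every center with $V(\xi,h)\not\subseteq(\log L)^{-1}V(\xi_0,h_0)$ is near one of them.
\end{lemma}
\begin{proof}
Normalize so that $\xi_0=0$, $h_0=1$, $\phi(0)=0$ and $\nabla\phi(0)=0$.

(a) We use the inductive hypothesis in a cylindrical form. Let $\Omega\subset\R^{d+1}$ be bounded, open and convex, and let $\pi\colon\R^{d+1}\to\R^d$ be a linear surjection. Suppose that each $u_p$ has spectrum close to $p$ and that $\Omega-\Omega\lesssim LM(p)$. Among the points $\pi p$, choose a maximal set of points $b$ for which the sets $b+\frac12M_{\pi\Omega}(b)$ are disjoint. Assign each $p$ to some $b$ close to $\pi p$, and let $u^b$ be the sum of the functions assigned to $b$. Apply Theorem \ref{weighted} on each translate of the range of $\pi^*$, with the weight system $\Psi(\cdot,B+(\Omega-\Omega)^\circ)$, and integrate over the translates. We obtain
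\begin{align}\label{cylinder}
\Psi\Big[\sum u_p,(\Omega-\Omega)^\circ\Big]\lesssim_\eps L^\eps\sum_b\Psi[u^b,K_b^\circ],\qquad K_b:=(\Omega-\Omega)\cap\pi^{-1}M_{\pi\Omega}(b).
\end{align}

First take $\Omega:=\{(\zeta,\tau):\zeta\in\operatorname{int}D_0,\ \phi(\zeta)<\tau<4\}$, $p:=(\xi,\phi(\xi)+2h)$ and $u_p:=e^{2iht}u_\xi$. Then $(\Omega-\Omega)^\circ\sim T(0,1)$, and the hypotheses above follow from \eqref{slow} and \eqref{polar}. Apply \eqref{cylinder} with $\ker\pi=\R(e,c)$.

Fix $b$ and a point $p_1$ assigned to it, and put $\Omega':=\Omega\cap(p_1+C\operatorname{int}K_b)$. If $C$ is large, then $M_{\Omega'}=M_\Omega$ at the points assigned to $b$ and on their spectra, because these Macbeath regions are $\lesssim K_b$. By \eqref{constancy}, we may replace $K_b^\circ$ by $(\Omega'-\Omega')^\circ$ at a cost of $(\log L)^C$.

We claim that $\Omega'$ is thin. By \eqref{near} for $p_1$, the line $r\mapsto(\zeta+re,\phi(\zeta)+cr-2h)$ misses $\Omega$. So there is an affine function $\lambda$ that is positive on $\Omega$ and vanishes on this line, and we may normalize it so that $\partial_\tau\lambda=1$. It equals $4h$ at $(\zeta,\phi(\zeta)+2h)$, and it factors through $\pi$. Positive affine functions are comparable at close points, and their oscillation on a Macbeath region is controlled by their value at its center. Hence $0<\lambda\lesssim h$ on $\Omega'$.

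Now apply \eqref{cylinder} to $\Omega'$ and the vertical projection $\pi'$, using the coordinates $(\xi,\lambda)$. If $k\in M_{\pi'\Omega'}(\xi)$, then $\overline{\Omega'}$ contains points $p+(\pm k,O(h))$, and it also contains $p\pm(0,h)$. By convexity,
\begin{align*}
M_{\pi'\Omega'}(\xi)\times[-h,h]\lesssim M_{\Omega'}(p)=M_\Omega(p).
\end{align*}
Thus each new set $K_{b'}$ is comparable to $M_\Omega(p)$ for every $p$ assigned to $b'$. By separation, there are only $O(1)$ such $p$. In view of \eqref{polar}, this proves (a).

(b) Put $r_0:=dh\log L$. If $V(\xi,h)\not\subseteq(\log L)^{-1}D_0^\circ$, then $r_0e\notin D(\xi,h)$ for some $e$ in a fixed Auerbach basis of $D_0$. Let $c_1:=e\cdot\nabla\phi(\xi)$. After replacing $e$ by $-e$ if necessary, we have $\phi(\xi+r_0e)>\phi(\xi)+c_1r_0+h$. By convexity, \eqref{near} then holds with $\zeta=\xi$ for all $c\in[c_1,c_1+h/r_0]$. Since $|c_1|\leq8$, we may take $c\in(d\log L)^{-1}\Z\cap[-9,9]$.
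\end{proof}

\section{Rigidity for broad families of lines}\label{rigidity}
This section involves no Fourier analysis. We consider a random point on a random line. At most scales, the velocity turns out to be nearly independent of the point, and the time nearly independent of the line. If the velocities are broad, this forces the position to be nearly invariant under a lattice, which lets us average the weight.

We write $\bH$ for entropy and $\bI$ for mutual information. We use Gibbs' inequality, $\bE\log g(Y)+\bH(Y)\leq\log\sum_yg(y)$, and its conditional form. Fix a weight system on $\R^{d+1}$ and a large integer $L$, and put
\begin{align*}
k:=4d+10,\qquad\delta:=L^{-k},\qquad J:=\delta^{-3}.
\end{align*}

\begin{lemma}\label{one scale}
Let $\st\in[0,L)$ and $\sv\in\R^d$ be finitely valued random variables with $|\sv|\lesssim1$, and let $X\in\R^d$ have a density. Suppose that $\bP(\dist(\sv,Z)\leq\frac1{2L})\leq\frac12$ for every affine hyperplane $Z$. Suppose also that the law of $(\st,\sv,X)$ is within $\delta^{1/2}$ in total variation of a law under which $\sv$ is independent of $(\st,X)$, and of a law under which $\st$ is independent of $(\sv,X-\st\sv)$. Then
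\begin{align*}
\bE\fR(X,\st)+\bH(\lfloor\st\rfloor)\leq\log L+O(\log\log L),
\end{align*}
where $\fR(z):=\log(\Psi(z,B)/\Psi(z,LB))$ and $B:=\{|x|\leq1,\ |t|\leq1\}$.
\end{lemma}
\begin{proof}
Let $f_t$ be the density of $X$ given $\st=t$, and let $g_v$ be the density of $X-\st\sv$ given $\sv=v$. Put $\Delta(t,v):=\|f_t(\cdot+tv)-g_v\|_1$. The two independence hypotheses give
\begin{align*}
\sum_{t,v}\bP(\st=t)\bP(\sv=v)\Delta(t,v)\lesssim\delta^{1/2}.
\end{align*}
So the set of $v$ with $\bE\Delta(\st,v)\leq C\delta^{1/2}$ has probability at least $\frac23$. In this set we can choose $v_0,\dots,v_d$, each at distance more than $\frac1{2L}$ from the affine span of its predecessors. Call $t$ \emph{good} if $\Delta(t,v_i)\leq\delta^{1/4}$ for all $i$. The other times have probability $O(\delta^{1/4})$. Since $|\fR|\lesssim\log L$, conditioning on $\st$ being good changes the left side of the claim by $O(1)$.

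Write $g:=g_{v_0}$. For good $t$ we have $\|g_{v_i}-g(\cdot+t(v_i-v_0))\|_1\leq2\delta^{1/4}$. Hence, for good $t$ and $t'$,
\begin{align}\label{invariance}
\|g(\cdot+(t-t')(v_i-v_0))-g\|_1\leq4\delta^{1/4}.
\end{align}
Let $G$ be the set of integer parts of good times. For $l\in G$, let $\tau_l$ be the least value of $|l-l'|$ over $l'\in G$ with $|l-l'|\geq2$. Choose good $t,t'$ with integer parts $l,l'$ attaining it. The vectors $(t-t')(v_i-v_0)$ generate a lattice whose fundamental cell has diameter $O(\tau_l)$. Let $\Gamma_l$ be its intersection with $B_{CL}$, where $C$ is large. If no such $l'$ exists, which happens for at most three $l$, put $\Gamma_l:=\{0\}$.

Each element of $\Gamma_l$ is a signed sum of $O(L^{d+1})$ generators. By \eqref{invariance}, translating $g$ by it changes $g$ by $O(1/L)$ in $L^1$. For good $t$ with $\lfloor t\rfloor=l$, we conclude from (W2) and Jensen's inequality that
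\begin{align*}
\bE[\fR(X,t)\mid\st=t]\leq\int g(y)\log a_l(y)\,dy+O(1),\qquad a_l(y):=\frac{\avg_{\gamma\in\Gamma_l}\Psi((y+\gamma+lv_0,l),B)}{\Psi((y,0),LB)}.
\end{align*}
By Gibbs' inequality, it now suffices to prove that $\sum_la_l(y)\lesssim L(\log L)^{d+1}$ for every $y$.

For the exceptional $l$, this bound on $a_l$ follows from (W2) and \eqref{average}. For the others, (W2) shows that $\Psi(\cdot,B)$ drops by a factor of at most $O(\tau_l)$ when we move across one lattice cell in space and by $\tau_l$ in time. So the numerator of $a_l(y)$ is at most
\begin{align*}
CL^{-d}\int_{|x-y|\leq C'L}\int_{|s-l|\leq\tau_l}\Psi((x,s),B)\,ds\,dx.
\end{align*}
The intervals $|s-l|\leq\tau_l$ have bounded overlap, by the minimality of $\tau_l$. Summing in $l$ and applying \eqref{average} finishes the proof.
\end{proof}

Next, let $z=(x,t)$ be a random point, and let $\theta_0,\dots,\theta_J$ be a random path down from the root of a finite tree. Suppose that $\theta_j$ determines a vector $v_j\in\R^d$ and a centered ellipsoid $V_j$. Put $\mathsf B_j:=\{(x',t'):|t'|\leq1,\ x'-t'v_j\in V_j\}$, and let $I_i$ be the $L$-adic interval of length $L^i$ containing $t$.

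\begin{proposition}\label{many scales}
Let $\fB\subseteq\{0,\dots,J-1\}$ omit at most $\eps J$ indices. Suppose that for a constant $C_1$:
\begin{itemize}
\item[(i)] if $j\leq i$, then $v_i-v_j\in C_1V_j$ and $V_i\subseteq C_1(\log L)^{-\#(\fB\cap[j,i))/2}V_j$;
\item[(ii)] if $j\in\fB$, then $\bP(v_J\in Z+L^{-1}V_j\mid z,\theta_j)\leq\frac12$ for every affine hyperplane $Z$;
\item[(iii)] for $i<J$, $\mathsf S_i$ is a discrete random variable that determines $\theta_i$ and $I_{i+1}$, and that determines $x-tv_i$ up to an error in $C_1^JL^iV_i$.
\end{itemize}
If $L$ is large in terms of $\eps$ and $C_1$, then
\begin{align*}
\bE\log\frac{\Psi(z,\mathsf B_0)}{\Psi(z,L^J\mathsf B_J)}\leq\sum_{i=0}^{J-1}\big(\log L-\bH(I_i\mid\mathsf S_i)\big)+O(\eps J\log L).
\end{align*}
\end{proposition}
\begin{proof}
Write $V_j=A_jB_1$, and let $\sg,\sg'$ be standard Gaussian vectors in $\R^d$, independent of each other and of everything else. Put $m:=\lceil k\log L\rceil$. For $j\in\fB$, let $j'$ be the $m$th element of $\fB$ after $j$, so that $V_{j'}\subseteq\frac\delta2V_j$. We consider pairs $(j,i)$ with $j\in\fB$, $i<J$ and $2\eps J\leq i-j\leq3\eps J$. For these, $\#(\fB\cap[j,i))\geq\eps J$, and in particular $j'$ exists.

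Let $t_0$ be the left endpoint of $I_{i+1}$, and introduce the normalized variables
\begin{align*}
\tilde t:=L^{-i}(t-t_0),\qquad\tilde v:=A_j^{-1}(v_J-v_j),\qquad\tilde x:=L^{-i}A_j^{-1}(x-tv_j).
\end{align*}
Put $\st:=\delta\lfloor\tilde t/\delta\rfloor$, and let $\sv$ be $A_j^{-1}(v_{j'}-v_j)$ rounded to $\delta\Z^d$, so that $|\sv-\tilde v|\lesssim\delta$. Put $X:=\tilde x+\sg$ and $Y:=X-\tilde t\tilde v$, and define
\begin{align*}
\alpha(j,i):=\bI(\st;\sv,Y\mid\theta_j,I_{i+1},Y+\sg'/\delta),\qquad\beta(j,i):=\bI(\sv;\st,X\mid\theta_j,I_{i+1},X+\sg'/\delta).
\end{align*}

Both quantities telescope. Let $r:=(1+\delta^{-2})^{1/2}$ and $y:=x-(t-t_0)v_J$. For fixed $i$, the variables $\st$ and $y$ do not depend on $j$. Set
\begin{align*}
F(j):=\bH(\st\mid\theta_j,I_{i+1},y+rL^iA_j\sg).
\end{align*}
Then $\alpha(j,i)=F(j)-\bH(\st\mid\theta_j,I_{i+1},\sv,Y)$. The node $\theta_{j'}$ determines $\theta_j$ and $\sv$. Since $rV_{j'}\subseteq V_j$, we can simulate $Y$ by adding independent noise to the observation in $F(j')$. Hence $\alpha(j,i)\leq F(j)-F(j')$, and so $\sum_j\alpha(j,i)\leq m\log(L/\delta)$.

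For fixed $j$, the variable $\sv$ does not depend on $i$. The function
\begin{align*}
G(i):=\bH(\sv\mid\theta_j,I_{i-k},x-tv_j+L^iA_j\sg)
\end{align*}
is nondecreasing and is $O(\log L)$. As $r\leq L/\delta$, we have $\beta(j,i)\leq G(i+k+1)-G(i)$, so $\sum_i\beta(j,i)\lesssim\log L$.

The sum of $\alpha+\beta$ over all pairs is therefore $O(J\log^2L)$. Fix a value $s$ of $i-j$ for which the sum over $j$ is $O(\eps^{-1}\log^2L)$. Since $J=\delta^{-3}$, all but $O(\eps J)$ indices $j<J$ have the property that $(j,j+s)$ is one of our pairs and $\alpha+\beta\leq\delta^2$. Fix such a $j$, and let $i=j+s$ and $W:=X+\sg'/\delta$.

Given $(z,\theta_J)$, the pair $(X-\st\sv,W)$ is obtained from $(Y,Y+\sg'/\delta)$ by shifting $\sg$ and $\sg'$ by $O(L\delta)$. This changes the joint law by $O(L\delta)$ in total variation. By Pinsker's inequality, the conditional law of $(\st,\sv,X)$ given $(\theta_j,I_{i+1},W)$ is thus within $O(L\delta)$, on average, of laws of the two kinds in Lemma \ref{one scale}. The hyperplane condition in that lemma follows from (ii). So the lemma applies in the normalized coordinates, outside an event of probability $O(L\delta^{1/2})$. By (W2), replacing $(X,\st)$ by $(\tilde x,\tilde t)$ costs $O(1)$. We conclude that
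\begin{align}\label{dilation}
\bE\log\frac{\Psi(z,L^i\mathsf B_j)}{\Psi(z,L^{i+1}\mathsf B_j)}\leq\log L-\bH(I_i\mid\theta_j,I_{i+1},W)+O(\log\log L).
\end{align}

By (i), $C_1^JV_i\subseteq V_j$ when $L$ is large. Hence $\mathsf S_i$ confines $\tilde x$ to a set of diameter $O(L)$. The noise in $W$ has size $1/\delta$, so $\bI(I_i;W\mid\mathsf S_i)\lesssim1$. It follows that the entropy in \eqref{dilation} is at least $\bH(I_i\mid\mathsf S_i)-O(1)$.

For the remaining $j$, the left side of \eqref{dilation} with $i=j+s$ is $O(\log L)$. For every $j$ we have $\mathsf B_{j+1}\lesssim\mathsf B_j$, so $\Psi(z,L^{i+1}\mathsf B_j)\lesssim\Psi(z,L^{i+1}\mathsf B_{j+1})$. We now sum in $j$, noting that each term $\log L-\bH(I_i\mid\mathsf S_i)$ is nonnegative. This proves the claim with $L^s\mathsf B_0$ and $L^{J+s}\mathsf B_J$ in place of $\mathsf B_0$ and $L^J\mathsf B_J$. By (W1), removing the factor $L^s$ costs $O(s\log L)=O(\eps J\log L)$.
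\end{proof}

\section{Induction on scales and proof of Theorem \ref{square}}\label{induction}
By Lemma \ref{graph to body}, the next proposition completes the induction and so proves Theorem \ref{weighted}.

\begin{proposition}\label{exponent zero}
$A(R)\lesssim_\eps R^\eps$ for every $\eps>0$.
\end{proposition}
\begin{proof}
Let $\sigma:=\limsup_{R\to\infty}\log A(R)/\log R$, which is finite. We may suppose that $\sigma\geq0$, and we normalize $h_0=1$.

\emph{Step 1: a tree of caps.} Consider scales $1=h_0>\dots>h_J$ and a fine $h_J$-family under $(\xi_0,1)$. Call its centers \emph{leaves}. For each $j$, choose a maximal set of leaves $\zeta$ for which the sets $\zeta+c_0D(\zeta,h_j)$ are disjoint. By \eqref{slow}, we can assign to each leaf $\xi$ such a point $\zeta_j(\xi)$ with
\begin{align*}
\xi-\zeta_j(\xi)\in33c_0\big(D(\xi,h_j)\cap D(\zeta_j(\xi),h_j)\big).
\end{align*}
A \emph{node} of level $j$ is a sequence $\theta=(\zeta_0(\xi),\dots,\zeta_j(\xi))$. Its center $\xi_\theta$ is the last entry, and we write $D_\theta,T_\theta,v_\theta$ for $D(\xi_\theta,h_j),T(\xi_\theta,h_j),v(\xi_\theta)$. There are $O(1)$ nodes of level $0$, and we treat one of them.

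The sums of $u_\xi$ over the leaves below the children of $\theta$ form an $h_{j+1}$-family under $(\xi_\theta,h_j)$. Iterating the definition of $A$, we get $A(R)\lesssim K^CA(K)^{\lfloor\log R/\log K\rfloor}$ for every $K\geq2$. Hence
\begin{align}\label{fekete}
K^\sigma\leq A(K).
\end{align}

\emph{Step 2: broad and narrow parts.} Fix a small $\eps>0$ and a large integer $L$ with $A(L)\leq L^{\sigma+\eps^2}$. Take $J$ as in Section \ref{rigidity} and $h_j:=L^{-j}$. Let $\psi$ be real, with spectrum in a small ball, and such that
\begin{align*}
|\psi(z)|\lesssim e^{-|z|^{2/3}},\qquad\sum_{l\in\Z^{d+1}}\psi(z-l)^2=1.
\end{align*}
Such a function is obtained from a Gevrey bump by Poisson summation. For $\theta$ of level $j<J$, choose a parallelepiped $P_\theta\sim D_\theta^\circ$. In the coordinates $(x-tv_\theta,t)$, tile $\R^{d+1}$ by translates $Q$ of $LJP_\theta\times[0,L^{j+1})$. Let $z_Q$ be their centers and $\psi_Q$ the corresponding copies of $\psi$.

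For each $\fB\subseteq\{0,\dots,J-1\}$ we define functions $u_\theta=u_\theta^{\fB}$, starting from $u_\theta:=u_\xi$ at the leaves. Suppose that they are defined for the children $\theta'$ of a node $\theta$ of level $j$, and put
\begin{align*}
e(Q,\theta'):=\|\psi_Qu_{\theta'}\|_2^2.
\end{align*}
For each $Q$ we discard children as follows. First discard those described in Lemma \ref{narrow}(b). Then, as long as the remaining children near some single pair carry more than half of the remaining sum of the $e(Q,\theta')$, discard them. If this happens $C_2\log L$ times, where $C_2$ is a large constant, discard all the rest. Let $\fC(Q)$ be the set of surviving children if $j\in\fB$, and the set of discarded children if $j\notin\fB$. Define
\begin{align*}
u_\theta:=\sum_Q\psi_Q^2\sum_{\theta'\in\fC(Q)}u_{\theta'}.
\end{align*}
The two choices at level $j$ add up to $\sum u_{\theta'}$. Hence $\sum u_\xi$ is the sum of the $2^J$ functions $u^\fB_{\theta_0}$ at the root $\theta_0$. By the Cauchy--Schwarz inequality,
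\begin{align}\label{pointwise}
|u_\theta|^2\lesssim\sum_Q|\psi_Q|\,\Big|\sum_{\theta'\in\fC(Q)}\psi_Qu_{\theta'}\Big|^2.
\end{align}

We must check that the cutoffs do not spread the spectra too far. Multiplication by $\psi_Q$ or $\psi_Q^2$ at level $j$ moves the frequency $\zeta$ by an element of $c_0J^{-1}D(\xi,h_{j+1})$, for any leaf $\xi$ below $\theta$. By \eqref{slow}, it changes $\tau-\phi(\zeta)$ by at most $c_0h_{j+1}$. By downward induction, the spectra of $\psi_Qu_{\theta'}$ and $\psi_Q^2u_{\theta'}$ lie in the union, over leaves $\xi$ below $\theta'$, of the sets
\begin{align*}
\{\zeta\in\xi+2c_0D(\xi,h_{j+1}),\ |\tau-\phi(\zeta)|\leq2c_0h_{j+1}\}.
\end{align*}
So, as $\theta'$ varies, these functions and their sums over $Q$ form $h_{j+1}$-families under $(\xi_\theta,h_j)$.

Fix $\fB$, and let $\fI_j:=\sum\Psi[u_\theta,T_\theta]$, summed over the nodes of level $j$. By the definition of $A$, we always have $\fI_j\leq A(L)\fI_{j+1}$. We claim that $\fI_j\leq L^{\eps^2}\fI_{j+1}$ when $j\notin\fB$. In that case $\fC(Q)$ consists of $O(\log L)$ sets, each near a single pair, and a remainder carrying at most $2^{-C_2\log L}\sum_{\theta'}e(Q,\theta')$. In \eqref{pointwise}, the former are handled by Lemma \ref{narrow}(a). For the remainder we use (W1), (W2) and the fact that $J$ is a fixed power of $L$. These give
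\begin{align*}
|\psi_Q|\Psi(\cdot,T_\theta)\lesssim L^C\Psi(z_Q,T_\theta),\qquad|\psi_Q|\Psi(z_Q,T_\theta)\lesssim L^C\Psi(\cdot,T_{\theta'}).
\end{align*}
So the remainders contribute $O(\fI_{j+1})$ if $C_2$ is large, and the claim follows. Consequently,
\begin{align}\label{case one}
\fI_0\leq L^{((1-\eps)\sigma+\eps^2)J}\fI_J\quad\text{if $\fB$ omits more than $\eps J$ indices.}
\end{align}

\emph{Step 3: energy inequalities.} Suppose now that $\fB$ omits at most $\eps J$ indices and that $\fI_0>0$. Put $\Lambda_j:=C_3^jLJ$. For $\theta$ of level $j<J$ we use a second tiling, by translates $S$ of $\Lambda_jP_\theta\times[0,L^{j+1})$ in the same coordinates, with centers $z_S$. Define
\begin{align*}
|(x,t)|_\theta:=\|x-tv_\theta\|_{\Lambda_jP_\theta}+L^{-j-1}|t|,\qquad\omega_S(z):=\exp(-|z-z_S|_\theta^{1/2}).
\end{align*}
If $C_3$ is large, then $|\cdot|_{\theta'}\leq\frac1{16}|\cdot|_\theta$ for children $\theta'$, by \eqref{slow}. Put
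\begin{align*}
E(S,\theta'):=\sum_{Q:\,\theta'\in\fC(Q)}\omega_S(z_Q)e(Q,\theta'),\qquad E(S):=\sum_{\theta'}E(S,\theta').
\end{align*}
The decay of $\psi$ gives
\begin{align}\label{E1}
E(S,\theta')\lesssim\int\omega_S|u_{\theta'}|^2.
\end{align}
At each fixed time, the functions $\psi_Qu_{\theta'}$ are almost orthogonal in $L^2_x$. By Bernstein's inequality in $t$, their squared $L^2_x$ norms are $O(L^{-j-1}e(Q,\theta'))$. So \eqref{pointwise} gives, for every interval $I$ of length $L^j$,
\begin{align}\label{E2}
\int_{t\in I}\omega_S|u_\theta|^2\lesssim L^{-1}E(S).
\end{align}
Now suppose $j+1<J$. Let $S'$ be a tile for $\theta'$, let $I$ have length $L^{j+1}$, and put $S'_I:=S'\cap\{t\in I\}$. Then
\begin{align*}
\sum_{S\cap S'_I\neq\emptyset}\omega_S(z)\lesssim\exp\big(-\tfrac12\dist_\theta(z,S'_I)^{1/2}\big)\lesssim\omega_{S'}(z)\exp\big(-\tfrac14(L^{-j-1}\dist(t,I))^{1/2}\big).
\end{align*}
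Combining this with \eqref{E1}, and with \eqref{E2} for $\theta'$, we obtain
\begin{align}\label{E3}
\sum_{S\cap S'_I\neq\emptyset}E(S,\theta')\lesssim L^{-1}E(S').
\end{align}

\emph{Step 4: a random path.} Choose $z$ with density $|u_{\theta_0}|^2\Psi(\cdot,T_{\theta_0})/\fI_0$. Given $z$ and $\theta_j$, let $S_j$ be the tile for $\theta_j$ containing $z$, and choose the child $\theta_{j+1}$ with probability $E(S_j,\theta_{j+1})/E(S_j)$. Only nodes with $u_\theta\neq0$ are reached, so the denominator is positive by \eqref{E2}. Put
\begin{align*}
b_j:=\bH(I_j\mid\theta_j,S_j),\qquad\fG_j:=\bE\log E(S_j)+\bH(\theta_j,S_j)=\bE\log E(S_j,\theta_{j+1})+\bH(\theta_{j+1},S_j).
\end{align*}
These quantities are finite because the functions are Schwartz. Jensen's inequality conditional on $(S_0,I_0)$, together with \eqref{E2}, gives
\begin{align*}
\log\fI_0\leq\bE\log\Psi(z,T_{\theta_0})+\fG_0+b_0-\log L+O(1).
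\end{align*}
Next, by the chain rule,
\begin{align*}
\bH(\theta_{j+1},S_j)\leq\bH(\theta_{j+1},S_{j+1})+b_{j+1}+\bH(S_j\mid\theta_{j+1},S_{j+1},I_{j+1}).
\end{align*}
So Gibbs' inequality and \eqref{E3} give $\fG_j\leq\fG_{j+1}+b_{j+1}-\log L+O(1)$. Finally, by Gibbs' inequality, \eqref{E1} and (W2),
\begin{align*}
\fG_{J-1}+\bE\log\Psi(z,T_{\theta_J})\leq\log\sum_{\theta_J,S}E(S,\theta_J)\sup_S\Psi(\cdot,T_{\theta_J})\leq\log(C\Lambda_J\fI_J).
\end{align*}
Adding these inequalities, we find that
\begin{align}\label{energy}
\log\frac{\fI_0}{\fI_J}\leq\bE\log\frac{\Psi(z,T_{\theta_0})}{\Psi(z,T_{\theta_J})}-\sum_{j=0}^{J-1}(\log L-b_j)+O(J).
\end{align}

We apply Proposition \ref{many scales} with $v_j:=v_{\theta_j}$, with $V_j$ the John ellipsoid of $V(\xi_{\theta_j},h_j)$, and with $\mathsf S_j:=(\theta_j,S_j)$. Note that $L^j\mathsf B_j\sim T_{\theta_j}$. To check (i), let $\xi$ be the final leaf. The bodies $V(\xi,h_j)\sim V_j$ are nested, and at each $j\in\fB$ they shrink by a factor $O(1/\log L)$, because of the first discarding step.

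To check (ii), write $Z=\{v:e\cdot v+c=0\}$ with $e\in\partial D_{\theta_j}$. If $v_J\in Z+L^{-1}V_j$, then $|e\cdot\nabla\phi(\xi)-c|\leq h_{j+1}$, so $\theta_{j+1}$ is near $(e,c)$. The conditional law of $\theta_{j+1}$ is a mixture over $Q$ of the laws proportional to $e(Q,\cdot)$ on $\fC(Q)$. Each of these gives that event probability at most $\frac12$. Condition (iii) is immediate. The proposition and \eqref{energy} now give $\fI_0\leq L^{C\eps J}\fI_J$.

Combining this with \eqref{case one}, and summing over the $2^J$ sets $\fB$, we obtain
\begin{align*}
A(L^J)\lesssim4^J\max\{L^{((1-\eps)\sigma+\eps^2)J},L^{C\eps J}\}.
\end{align*}
For large $L$, \eqref{fekete} with $K=L^J$ gives $\sigma\leq\max\{(1-\eps)\sigma+2\eps^2,2C\eps\}$. Thus $\sigma\lesssim\eps$, and so $\sigma=0$.
\end{proof}

{\bf Proof of Theorem \ref{square}.} Normalize so that $B_1\subseteq\overline\Omega\subseteq B_n$; then $M(p)\supseteq B_{1/R}$. Let $\chi$ be a Schwartz cutoff adapted to $B_R$, with $|\chi|\geq1$ there and with spectrum in $B_{1/(4R)}$. Apply Proposition \ref{majorant} to $\chi\sum u_p$, with $R^3$ in place of $R$. Then $\|\chi\Psi(\cdot,B_1)\|_n\lesssim(\log R)^2$. By Theorem \ref{weighted}, (W1) and H\"older's inequality,
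\begin{align*}
\Big\|\sum u_p\Big\|_{L^{q_n}(B_R)}^2\lesssim R^\eps\sum\Psi[\chi u_p,B_1]\lesssim R^{2\eps}\Big\||\chi|\sum|u_p|^2\Big\|_{q_n/2}.
\end{align*}
Raise this to the power $q_n/2$ and sum over a boundedly overlapping cover by translates of $B_R$. \qed

\section{Removing the loss and proof of Theorem \ref{restriction}}\label{removal}
We return to the setting of the introduction and write $q_*:=q_N$. Only the open set $U^+$ on which $\phi$ is $C^2$ and $w>0$ matters. On that set $\nabla\phi$ is injective, with Jacobian $w^{d+2}$. Our first estimate holds without tameness.

\begin{proposition}\label{local}
If $f$ is supported where $|\Xi|\leq1$, then $\|\fE f\|_{L^{q_*}(B_R)}\leq C_{d,\eps}R^\eps\|f\|_{L^{q_*}(\mu)}$ for all $R\geq2$.
\end{proposition}
\begin{proof}
Affine surface measure is invariant under rotations. We may therefore split the surface into $O(1)$ pieces according to the normal direction, rotate, and replace $\phi$ by the supremum of the relevant tangent planes. So assume that $\phi$ is $1$-Lipschitz on $|\xi|<4$ and that $f$ is bounded and supported in $B_1$.

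Choose a maximal set of $\xi\in B_1$ for which the sets $\xi+c_0D(\xi,1/R)$ are disjoint. Write $f=\sum f_\xi$, with disjoint supports contained in $\xi+33c_0D(\xi,1/R)$. Since $D(\xi,1/R)\supseteq B_{1/R}$, the functions $\chi\fE f_\xi$ form a $(1/R)$-family under $(0,4)$, with $\chi$ as in the preceding proof. Let $\Psi$ be given by Proposition \ref{majorant} for $\chi\fE f$ and the radius $R^3$. Put
\begin{align*}
T_v:=\{|t|\leq R,\ |x-tv|\leq1\},\qquad\Psi^*(v):=R^{-1}+\sup_{|z|\leq R^{3/2}}\Psi(z,T_v).
\end{align*}
On the support of $f_\xi$ we have $T_{v(\zeta)}\lesssim T(\xi,1/R)$. By Proposition \ref{exponent zero}, Plancherel's theorem in $x$, and H\"older's inequality,
\begin{align*}
\|\fE f\|_{L^{q_*}(B_R)}^2\lesssim R^{1+\eps}\int|f|^2\,w\,\Psi^*(v(\zeta))\,d\mu(\zeta)\leq R^{1+\eps}\|f\|_{L^{q_*}(\mu)}^2\|\Psi^*\|_{L^N(B_1)}.
\end{align*}
The last step uses $w^Nd\mu=dv$.

It remains to bound $\Psi^*$, which is constant up to bounded factors at scale $1/R$. For $v$ in a $(1/R)$-net, let $z_v$ nearly attain the supremum. Put $\lambda:=R^{5/2}$ and
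\begin{align*}
Y_v:=z_v+\{\lambda\leq t\leq2\lambda,\ |x-tv|\leq\lambda/R\}.
\end{align*}
For large $R$ these sets lie in $B_{R^3}$. They have bounded overlap, because $|x/t-v|\lesssim1/R$ on $Y_v$. By (W1) and (W2), $\Psi(\cdot,B_1)\gtrsim(R/\lambda)\Psi(z_v,T_v)$ on $Y_v$. Since $|Y_v|\sim\lambda^NR^{-d}$, we get $\|\Psi^*\|_{L^N(B_1)}\lesssim R^{-1}(\log R)^2$, as required.
\end{proof}

From now on $\phi$ belongs to a fixed tame family, on which constants may depend. We enlarge the family so that it is closed under affine changes of $\xi$, positive multiples, and addition of affine functions. We use the following standard facts about definable families \cite{vdD}, \cite{KP}. Sets have boundedly many connected components. Functions of one variable have boundedly many intervals of monotonicity. Two points in one component of a subset of $B_A$ can be joined within that set by a path of length $O(A)$.

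Define the conormal $\nu:=w^{-1}(-\nabla\phi,1)$. The map $(r,\xi)\mapsto y=r\nu(\xi)$ is injective for $r>0$, and $dy=r^d\,dr\,d\mu$. In particular,
\begin{align}\label{conormal}
\mu(\nu^{-1}(K))\leq N|K|\quad\text{for every body }K.
\end{align}
Regard $\Xi$ as a function of $y$. It is the unique point of $\Sigma$ minimizing $y\cdot\Xi$, so it is the gradient of a concave function, and $G(y):=-D\Xi(y)$ is a nonnegative symmetric matrix. Its kernel is $\R y$. Its upper left $d\times d$ block is $(w/r)(D^2\phi)^{-1}$, and hence
\begin{align}\label{cofactor}
\operatorname{cof}G(y)=r^{-d-2}\,y\otimes y.
\end{align}
A \emph{frame} is a centered ellipsoid $T\subset\R^N$ with $|T|=|B_1|$. Put
\begin{align*}
W(T,A):=\{\xi\in U^+:\nu(\xi)\in AT,\ \ y\cdot G(\nu(\xi))y\leq A\text{ for all }y\in T\}.
\end{align*}
Volume-preserving maps $(\xi,\tau)\mapsto(B\xi,a\tau+b\cdot\xi)$ with $a>0$ preserve $\mu$ and act on $\nu$ by the inverse transpose. Any one frame can thus be normalized to $B_1$.

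In the next three lemmas, $E\subseteq U^+$ satisfies $\mu(E)\leq1$, and $|f|\leq\chi_E$. The first refines Oberlin's argument \cite{Oberlin}, using a determinant estimate of the type in \cite{Gressman}.

\begin{lemma}\label{inverse}
Let $0<\delta\leq1$. If $\mu(E\cap\nu^{-1}(K))\leq\delta$ for every body with $|K|\leq1/\delta$, then $\|\fE f\|_4\lesssim\delta^c$ for some $c=c(d)>0$. In particular, $\|\fE f\|_4\lesssim1$ always.
\end{lemma}
\begin{proof}
By \eqref{conormal} and the hypothesis, $\mu(E\cap\nu^{-1}(K))\lesssim\delta^{1/4}|K|^{3/4}$ for all bodies $K$. Given a symmetric Borel set $F\subset\R^N$, let
\begin{align*}
E(\xi_0):=\{\xi\in E:\Xi(\xi)-\Xi(\xi_0)\in F,\ w(\xi)\geq w(\xi_0)\},\qquad b(\xi_0):=\mu(E(\xi_0)).
\end{align*}
The map $(\xi_0,\dots,\xi_d)\mapsto(\Xi(\xi_j)-\Xi(\xi_0))_{j=1}^d$ has Jacobian $|\det(\nu(\xi_0),\dots,\nu(\xi_d))|$ with respect to $\mu^N$. By tameness, each point has boundedly many regular preimages. Thus
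\begin{align*}
\int_E\int_{E(\xi_0)^d}|\det(\nu(\xi_0),\dots,\nu(\xi_d))|\,d\mu^N\lesssim|F|^d.
\end{align*}

Fix $\xi_0$ with $b>0$. Sample $d+1$ independent points of $E(\xi_0)$, and let $y_1,\dots,y_{d+1}$ be the projections of their conormals to $\R^d\times\{0\}$ along $\nu(\xi_0)$. By \eqref{conormal}, any $d$ of them are almost surely independent. With probability at least $1/N$, the first $d$ have the largest determinant. In that case $y_{d+1}\in P:=\sum_{j\leq d}[-y_j,y_j]$, by Cramer's rule. By Markov's inequality, some such $P$ has probability at least $1/(2N)$ and volume $O(\bE|\det(y_1,\dots,y_d)|)$.

Since $w\geq w(\xi_0)$ on $E(\xi_0)$, the corresponding conormals lie in $K:=P+[-\nu(\xi_0),\nu(\xi_0)]$. So $|K|\gtrsim\delta^{-1/3}b^{4/3}$, and the inner integral above is $\gtrsim b^d|K|\gtrsim\delta^{-1/3}b^{d+4/3}$. Let $\gamma$ be the pushforward of $\mu\times\mu$ on $E^2$ under $\Xi(\xi)-\Xi(\xi')$. Then
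\begin{align*}
\gamma(F)\leq2\int_Eb\,d\mu\lesssim(\delta^{1/3}|F|^d)^{1/(d+4/3)}.
\end{align*}
Thus $\gamma$ has mass at most $1$ and norm $O(\delta^{c'})$ in $L^{1+3d/4,\infty}$. Since $1+3d/4>2$, Plancherel's theorem gives $\|\fE f\|_4^2\lesssim\|\gamma\|_2\lesssim\delta^{2c}$.
\end{proof}

\begin{lemma}\label{unbalanced}
Let $A'\geq A\geq1$. If $E\subseteq\nu^{-1}(AT)\setminus W(T,A')$, then $(\fE f)^2=g_1+g_2$, where $\|g_1\|_\infty\lesssim A^d(A')^{-1/4}$ and $\|g_2\|_2^2\lesssim A^N(A')^{-1/2}$.
\end{lemma}
\begin{proof}
Take $T=B_1$. Up to a constant, $(\fE f)^2$ is an integral over pairs $y,y'$ in $\{r\nu(\xi):\xi\in E,\ 1\leq r\leq2\}$. This set lies in $B_{2A}$ and has measure $O(1)$, and $\|G\|\geq A'/2$ on it. Let $g_1$ come from the pairs with $y'\cdot G(y)y'\leq(A')^{1/2}$. For fixed $y$, this condition confines $y'$ to a slab of width $O((A')^{-1/4})$, which gives the first bound.

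For the other pairs, \eqref{cofactor} gives
\begin{align*}
\det(G(y)+G(y'))\geq\operatorname{tr}(G(y)\operatorname{cof}G(y'))\gtrsim(A')^{1/2}.
\end{align*}
For fixed $b=y'-y\in B_{4A}$, we claim that $y\mapsto\Xi(y)+\Xi(y+b)$ is injective on these pairs. Indeed, $(\Xi(y)-\Xi(y_1))\cdot(y-y_1)\leq0$, with equality only if $y_1$ is parallel to $y$. So if $y$ and $y_1$ have the same image, then $y-y_1$ is parallel to both $y$ and $y+b$. These two vectors are independent because $G(y)y=0$, and the claim follows. Hence the pushforward of these pairs under $\Xi(y)+\Xi(y')$ has density $O(A^N(A')^{-1/2})$ and mass $O(1)$. Plancherel's theorem gives the second bound.
\end{proof}

We will twice use the covering argument from Tao's $\eps$-removal lemma \cite{Tao}, in the following form. Consider a metric space with at most $n$ points and radii $r_0,\dots,r_k$ with $r_{i+1}\geq10r_i$. Then the space splits into at most $kn^{1/k}$ \emph{colors}. Each color is, for some $i<k$, a union of clusters of diameter at most $4r_i$ at mutual distance at least $r_{i+1}/2$.

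To see this, assign to each point $y$ an index $i$ with $\#B(y,r_i)\geq n^{i/k}$ and $\#B(y,r_{i+1})\leq n^{(i+1)/k}$. Among the points of index $i$, form clusters around a maximal set of centers at distance more than $2r_i$ from one another. At most $n^{1/k}$ centers lie within $r_{i+1}-r_i$ of any given one, so we can color them greedily.

\begin{lemma}\label{bounded piece}
Let $A\geq2$, $\eta\geq1/A$ and $E\subseteq W(T,A)$. Then $X:=\{|\fE f|>\eta\}$ is covered by $O(A^C)$ translates of $T$, and
\begin{align*}
|X|\lesssim_\eps A^\eps\eta^{-q_*}(\mu(E)+1/A).
\end{align*}
\end{lemma}
\begin{proof}
Take $T=B_1$ and write $W:=W(T,A)$. The set $\nu(W)\subseteq B_A$ is definable, and $\|D\Xi\|\leq A$ on it. By tameness, $\Xi(W)$ is covered by $O(1)$ balls of radius $O(A^2)$. The modulus of each corresponding piece of $\fE f$ is $O(A^2)$-Lipschitz and has $L^4$ norm $O(1)$. This proves the covering statement.

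Next we claim that, for every cube $Q$ of side at most $1$ and every $z=(x,t)$ with $|z|\geq1$,
\begin{align}\label{decay}
\Big|\int_{W\cap\Xi^{-1}(Q)}e^{iz\cdot\Xi}\,d\mu\Big|\lesssim A^N|z|^{-1/4}.
\end{align}
Each of the conditions $w>|z|^{1/4}$ and $|x+t\nabla\phi|<|z|^{1/2}$ confines $\nu$ to a slab of width $O(A|z|^{-1/4})$. These parts are controlled by \eqref{conormal}. On the rest, some partial derivative of the phase is $\gtrsim|z|^{1/2}$ in size. This derivative is monotone along the corresponding lines, and each line contributes $O(1)$ intervals on which $w$ is monotone. Van der Corput's lemma gives \eqref{decay}.

Now color the centers of the $n\lesssim A^C$ unit balls covering $X$, using $r_0:=A^{C'}$ and $r_{i+1}:=r_i^{C'}$ with $C'$ large. One color is covered by balls $z_l+B_R$, where $R=5r_i$ and $|z_l-z_{l'}|\geq r_{i+1}/2$. Partition $W$ into cells $W\cap\Xi^{-1}(Q)$, with $Q$ of side $R^{-2}$. Let $f_l$ be the conditional expectation of $e^{iz_l\cdot\Xi}f$ on these cells with respect to $\mu$. Then $|f_l|\leq1$, and
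\begin{align*}
|\fE f(z_l+z)-\fE f_l(z)|\leq C/R\leq\eta/2\quad\text{for }z\in B_R.
\end{align*}
On each cell, apply Schur's test and \eqref{decay} to the Gram matrix of the functions $e^{iz_l\cdot\Xi}$. Summing over the $O((AR)^{2N})$ cells and using $|f|\leq1$, we get
\begin{align*}
\sum_l\|f_l\|_{q_*}^{q_*}\leq\sum_l\|f_l\|_2^2\leq\mu(E)+C(AR)^{2N}nA^Nr_{i+1}^{-1/4}\leq\mu(E)+1/A.
\end{align*}
The pair $(q_*,q_*)$ lies on the scaling line. So, after a dilation, Proposition \ref{local} gives $\|\fE f_l\|_{L^{q_*}(B_R)}\lesssim(A^2R)^{\eps'}\|f_l\|_{q_*}$. Therefore
\begin{align*}
|X|\lesssim kn^{1/k}r_k^{C\eps'}\eta^{-q_*}(\mu(E)+1/A).
\end{align*}
Choose $k$ large and then $\eps'$ small.
\end{proof}

{\bf Proof of Theorem \ref{restriction}.} We will show that if $\mu(E)=1$, $|f|\leq\chi_E$ and $0<\eta<1$, then
\begin{align}\label{weak type}
|\{|\fE f|>\eta\}|\lesssim_\eps\eta^{-q_*-\eps}.
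\end{align}
After the scaling $\phi\mapsto a\phi$, this is the restricted weak type estimate at every point of the scaling line with $q>q_*$. Since $p<q$ there, real interpolation then gives the theorem. By Lemma \ref{inverse}, we may assume that $\eta$ is small in terms of $\eps$.

Let $A:=\eta^{-C}$ with $C$ large. Repeatedly remove from $E$ a subset of measure more than $1/A$ whose conormals lie in a body of volume at most $A$. This gives a partition $E=E_0\cup E_1\cup\dots\cup E_n$ with $n\leq A$, and frames $T_j$ with $\nu(E_j)\subseteq AT_j$ for $j\geq1$. By Lemma \ref{inverse}, $\|\fE(f\chi_{E_0})\|_4\lesssim\eta$.

Let $A':=A^{C'}$ with $C'$ large. By Lemma \ref{unbalanced}, the sets $E_j\setminus W(T_j,A')$ together contribute at most $\eta/4$ to $|\fE f|$, outside a set of measure $O(1)$. It remains to estimate the set where $|\sum_j\fE f_j|>\eta/2$, where $f_j$ is the restriction of $f$ to $E_j\cap W(T_j,A')$.

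Define the distance $\rho(T,T')$ between frames as the least $\rho$ with $T\subseteq e^\rho T'$ and $T'\subseteq e^\rho T$. Any translates of $T$ and $T'$ intersect in measure $O(e^{-\rho(T,T')})$. By Lemma \ref{bounded piece}, the set $X_j:=\{|\fE f_j|>A^{-3}\}$ is covered by $A^{O(1)}$ translates of $T_j$. So if $r_0:=C''\log A$ with $C''$ large, then the set
\begin{align*}
Z:=\bigcup_{\rho(T_j,T_l)\geq r_0}X_j\cap X_l
\end{align*}
has measure $O(1)$.

Color the indices $j$ using $\rho$ and the radii $r_i:=10^ir_0$. For a cluster $\fC$, let $f_\fC:=\sum_{j\in\fC}f_j$ and $E_\fC:=\bigcup_{j\in\fC}E_j$. At a point outside $Z$, at most one cluster of each color contains an index $j$ with $|\fE f_j|>A^{-3}$. Hence, outside $Z$, the inequality $|\sum\fE f_j|>\eta/2$ forces
\begin{align*}
|\fE f_\fC|>\eta_1:=\eta/(4kA^{1/k})\quad\text{for some cluster }\fC.
\end{align*}
Each $f_\fC$ is supported in a single set $W(T,A^{C_k})$. Lemma \ref{bounded piece} therefore gives
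\begin{align*}
|\{|\fE f|>\eta\}|\lesssim1+A^{C_k\eps'}\eta_1^{-q_*}\sum_\fC\big(\mu(E_\fC)+1/A\big)\lesssim_kA^{C_k\eps'+q_*/k}\,\eta^{-q_*}.
\end{align*}
Choosing $k$ large and then $\eps'$ small proves \eqref{weak type}. \qed

\section{Possible improvements}\label{improvements}
Tameness enters in three places: the multiplicity bound in Lemma \ref{inverse}, the decay estimate \eqref{decay}, and the covering of $\Xi(W(T,A))$ by boundedly many balls. The last appears to be the main obstacle to the full Conjecture \ref{conj}. A general convex hypersurface may contain many small curved pieces at arbitrarily large distances from one another. To sum them, one would need an estimate whose loss depends on the number of pieces rather than on the ratio of scales. Theorem \ref{weighted} does not provide this.

Sections \ref{weights} and \ref{rigidity} do not use the convexity of the hypersurface, and they may be useful for hyperbolic hyperboloids. Lemma \ref{narrow} and the tree of caps do use it, and we make no claim about indefinite signature.

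\end{document}
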